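\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cO{\mathcal{O}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\eps{\varepsilon}
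\newcommand\ab{\mathrm{ab}}
\newcommand\avg{\frac{1}{|\Phi_n|}\sum_{\gamma\in\Phi_n}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Density finite sums in amenable groups]{The density finite sums theorem in amenable groups and unique ergodicity of systems of finite order for arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the countable amenable groups in which, for every $k$, each set of positive upper Banach density contains a shift of all ordered products of at most $k$ terms of an infinite sequence. The only obstruction comes from the power maps of the compactifications of the group. For fixed $k$ we obtain a sharp criterion when the shift may depend on the number of factors. Our main theorem contains the theorem of Ackelsberg, Jamneshan, and Shalom for abelian groups, and applies to all finitely generated virtually nilpotent groups and all simple amenable groups that are infinite. Its proof uses the Furstenberg--Zimmer tower and no Host--Kra theory. By a separate argument, we show that minimal systems of finite order are uniquely ergodic for every acting group, which answers a question of Glasner, Gutman, and Ye.
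\end{abstract}

\maketitle

\section{Introduction}

By Hindman's theorem \cite{Hin}, some cell of each finite partition of $\N$ contains all finite sums from an infinite sequence. For sets of positive density one has to allow a shift and to bound the number of summands. Kra, Moreira, Richter, and Robertson \cite{KMRR} proved that these two concessions suffice. Ackelsberg, Jamneshan, and Shalom recently found the exact scope of this \emph{density finite sums theorem} among abelian groups.

\begin{theorem}[{\cite[Theorem 1]{AJS}}]\label{thm:AJS}
Fix $k\ge1$ and a countably infinite abelian group $\Gamma$. Every subset of $\Gamma$ of positive upper Banach density contains a shift of all nonempty sums of at most $k$ distinct elements of some infinite set if and only if $\Gamma/m\Gamma$ is finite for $1\le m\le k$.
\end{theorem}

The purpose of this paper is to remove commutativity. Let $\Gamma$ be a countable amenable group. F{\o}lner sequences are always left F{\o}lner sequences, so $|\gamma\Phi_n\triangle\Phi_n|/|\Phi_n|\to0$ for all $\gamma$. The upper Banach density of $A\subseteq\Gamma$ is $d^*(A)=\sup_\Phi\limsup_n|A\cap\Phi_n|/|\Phi_n|$. For a sequence $B=(b_i)_{i\in\N}$ in $\Gamma$, put
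\[
B^{(m)}\coloneqq\{b_{i_1}b_{i_2}\cdots b_{i_m}: i_1<i_2<\dots<i_m\}.
\]
The divisibility condition of Theorem \ref{thm:AJS} is replaced by the following one.

\begin{definition}
A \emph{compactification} of $\Gamma$ is a compact metrizable group $K$ together with a homomorphism $\Gamma\to K$ with dense image. We say that $\Gamma$ has \emph{property $(P_k)$} if for every compactification $K$ and every Haar null set $N\subseteq K$ there is $s\in K$ with $s,s^2,\dots,s^k\notin N$.
\end{definition}

\begin{maintheorem}\label{thm:main}
For a countably infinite amenable group $\Gamma$ and $k\ge1$, the following are equivalent.
\begin{itemize}
\item[(i)] Whenever $A\subseteq\Gamma$ and $d^*(A)>0$, there are an injective sequence $B$ in $\Gamma$ and $t_1,\dots,t_k\in\Gamma$ with $t_mB^{(m)}\subseteq A$ for $1\le m\le k$.
\item[(ii)] $\Gamma$ has property $(P_k)$.
\end{itemize}
Moreover, one can take $t_1=\dots=t_k$ in \textup{(i)} if $\Gamma$ has $(P_\ell)$ for every $\ell$, and also if $\Gamma$ is abelian and has $(P_k)$.
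\end{maintheorem}

For abelian groups, $(P_k)$ is the condition in Theorem \ref{thm:AJS} (Lemma \ref{lem:nilpotent}), so Theorem \ref{thm:main} contains that result. For fixed $k$ and general $\Gamma$, the equivalence would be false with a common shift (Example \ref{ex:shifts}).

Say that $\Gamma$ \emph{satisfies the density finite sums theorem} if (i) holds with a common shift for every $k$. This is the statement that \cite{KMRR} proves for the integers.

\begin{maincorollary}\label{cor:main}
A countably infinite amenable group $\Gamma$ satisfies the density finite sums theorem if and only if it has $(P_k)$ for every $k$. In particular:
\begin{itemize}
\item[(i)] a nilpotent $\Gamma$ satisfies it if and only if $\Gamma^{\ab}/m\Gamma^{\ab}$ is finite for every $m\ge1$, where $\Gamma^{\ab}$ is the abelianization;
\item[(ii)] $\Gamma$ satisfies it if $\Gamma$ is finitely generated and virtually nilpotent, or if $\Gamma$ is simple;
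\item[(iii)] it fails, already for $k=2$, in the Baumslag--Solitar group $\Z[1/2]\rtimes\Z$.
\end{itemize}
\end{maincorollary}

\subsection*{Overview of previous work}
The subject starts from the solution of Erd\H{o}s's $B+C$ problem by Moreira, Richter, and Robertson \cite{MRR}. In the integers, the density finite sums theorem was proved for $k=2$ in \cite{KMRR2} and for all $k$ in \cite{KMRR}. Before \cite{AJS}, the sufficiency part of Theorem \ref{thm:AJS} was known for $k=2$ by Charamaras and Mountakis \cite{CM} and for $k=3$ by Ackelsberg and Jamneshan \cite{AJ}. Necessity is due to Ackelsberg \cite{Ack}.

The closest result for non-abelian groups is \cite{CM}. It gives statement (i) for $k=2$, even with $t_1=e$, under a sufficient condition called square absolute continuity, and deduces (i) for $k=2$ in finitely generated virtually nilpotent groups. It also shows that the order of the factors cannot be reversed. To our knowledge, no case with $k\ge3$ was known for a group that is not virtually abelian.

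The proofs for $k\ge3$ in \cite{KMRR,AJ,AJS} rely on the algebraic structure of Host--Kra factors. For sumsets $B_1+\dots+B_k$ in abelian groups, Li and Su \cite{LS} avoid this theory, building on \cite{KMRR3}. Their induction on the dimension of a cube carries along a genericity condition and a condition on topological supports. We carry a similar pair of conditions through a different induction. A model-theoretic treatment of infinite sumsets has appeared in \cite{MP}; we have not been able to consult its text.

\subsection*{Discussion of main results}
As in \cite{KMRR2,KMRR}, we look for an \emph{Erd\H{o}s progression} in a topological system $X$. This is a tuple $(x_0,\dots,x_k)$ such that
\[
\gamma_n(x_0,\dots,x_{k-1})\longrightarrow(x_1,\dots,x_k)
\]
for some injective sequence $(\gamma_n)$ in $\Gamma$. The difficulty is that $x_0$ must be a prescribed point $a$, which need not be typical for the invariant measure $\mu$.

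The measure-theoretic counterpart of a progression is an ergodic joining of $k+1$ copies of $\mu$ whose first $k$ and last $k$ coordinates have the same law. We call such joinings \emph{stationary}, and they are easy to construct. On the Kronecker factor $K$, a stationary ergodic joining lives on tuples $(z,zs,\dots,zs^k)$ with a fixed \emph{step} $s$. Our main dynamical result turns these joinings into progressions starting at $a$. Precise definitions are in Section \ref{sec:pointed}.

\begin{maintheorem}\label{thm:dyn}
For every pointed system $(X,\mu,a)$ with Kronecker group $K$ there is a Haar null set $N\subseteq K$ with the following property. If $k\ge1$ and $\eta$ is a stationary ergodic joining on $X^{k+1}$ whose step $s$ satisfies $s,\dots,s^k\notin N$, then there is an Erd\H{o}s progression $(a,x_1,\dots,x_k)$ whose orbit closure contains $\supp\eta$.
\end{maintheorem}

We choose the $x_j$ at random, one level of the Furstenberg--Zimmer tower at a time, with the same division into compact, limit, and weakly mixing steps as in the ergodic proof of Szemer\'edi's theorem \cite{Fur81}. The joining may impose many relations among the coordinates, and we never identify them. It is enough to know that each single coordinate is conditionally distributed in the canonical way at each level. Proposition \ref{prop:key} shows that this follows from a condition on the step alone. This is why no obstruction arises above the Kronecker factor.

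In \cite{AJS}, Theorem \ref{thm:AJS} is derived from the unique ergodicity of minimal systems of finite order for countable abelian groups \cite[Theorem 4]{AJS}. We do not need that result, but it too holds without commutativity.

\begin{maintheorem}\label{thm:ue}
Let $G$ be any group and $k\ge1$. A minimal $G$-system of order $k$ on a compact metrizable space has exactly one invariant probability measure.
\end{maintheorem}

This answers \cite[Question 10.3]{GGY} for metrizable systems, with no restriction on the group. The proof shows that the dual function of an invariant function has a point of continuity. Continuity of dual functions is an idea from \cite{HK,CS}.

We have not found the sharp condition for a common shift when $k$ is fixed and $\Gamma$ is not abelian.

\begin{question}
Suppose that the element $s$ in the definition of $(P_k)$ can always be chosen arbitrarily close to the identity. Can one take $t_1=\dots=t_k$ in Theorem \ref{thm:main}\,(i)?
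\end{question}

Our results also leave open the question in \cite{AJS} about unrestricted products $B_1\cdots B_k$ in amenable groups.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} fixes terminology and states the structure theory that we use. Section \ref{sec:joinings} studies joinings along the Furstenberg--Zimmer tower, and Section \ref{sec:realization} proves Theorem \ref{thm:dyn}. Section \ref{sec:ue}, which is independent of the others, proves Theorem \ref{thm:ue}. Section \ref{sec:reformulation} translates the combinatorial problem into dynamics. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Sections \ref{sec:main} and \ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

From now on $\Gamma$ is a countably infinite amenable group. A topological $\Gamma$-system is a compact metrizable space with a left action by homeomorphisms. Products carry the diagonal action, $\cO(x)$ is the orbit closure of $x$, and measures are Borel probability measures. A compactification $K$ is a $\Gamma$-system under left multiplication, and its only invariant measure is the Haar measure $m_K$.

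\subsection{Generic points}
A point $a$ is \emph{generic} for $\mu$ along a F{\o}lner sequence $\Phi$ if $\avg\delta_{\gamma a}\to\mu$ in the weak* topology. The following is standard; see \cite[\S2]{CM}.

\begin{lemma}\label{lem:generic}
Let $\mu$ be an ergodic measure on a topological $\Gamma$-system. Then $\cO(x)=\supp\mu$ for $\mu$-a.e.\ $x$. A point $a$ satisfies $\supp\mu\subseteq\cO(a)$ if and only if it is generic for $\mu$ along some F{\o}lner sequence. In that case $\{\gamma:\gamma a\in U\}$ is infinite for every open $U$ meeting $\supp\mu$.
\end{lemma}

\subsection{The Furstenberg--Zimmer tower}
Let $\mu$ be an ergodic measure on $X$, and let $\cZ$ be an invariant sub-$\sigma$-algebra of the Borel $\sigma$-algebra $\cB$. We write $\cZ^+$ for its maximal compact extension. Thus $L^2(\cZ^+)$ is the closure of the union of the finitely generated $\Gamma$-invariant $L^\infty(\cZ)$-submodules of $L^\infty(\mu)$.

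A \emph{frame} over $\cZ$ is a bounded measurable map $u\colon X\to\C^d$, viewed as a column vector, such that almost everywhere
\[
\E[uu^*\mid\cZ]=I\qquad\text{and}\qquad u(\gamma x)=\rho_u(\gamma,x)u(x)\quad(\gamma\in\Gamma),
\]
where each $\rho_u(\gamma,\cdot)$ is $\cZ$-measurable and takes values in the unitary matrices.

\begin{theorem}[{Furstenberg \cite{Fur77}, Zimmer \cite{Zim}; see \cite[Ch.~9]{Gla}, \cite[Ch.~3]{KL}}]\label{thm:FZ}\leavevmode
\begin{itemize}
\item[(i)] There is a countable family of frames over $\cZ$, one of them the constant $1$, such that $\E[uv^*\mid\cZ]=0$ for distinct members $u,v$, and whose entries generate a dense $L^\infty(\cZ)$-submodule of $L^2(\cZ^+)$.
\item[(ii)] For $f\in L^\infty(\mu)$ and any F{\o}lner sequence $\Phi$, we have $\E[f\mid\cZ^+]=0$ if and only if
\[
\lim_{n\to\infty}\avg\big\|\E[(f\circ\gamma)\bar f\mid\cZ]\big\|_2^2=0.
\]
\end{itemize}
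\end{theorem}

The \emph{Kronecker factor} $\cZ_1$ is the maximal compact extension of the trivial $\sigma$-algebra. Every invariant function on $(X^2,\mu\times\mu)$ is $\cZ_1\otimes\cZ_1$-measurable. Put $\cZ_{\alpha+1}=\cZ_\alpha^+$, and $\cZ_\lambda=\bigvee_{\alpha<\lambda}\cZ_\alpha$ for limit ordinals $\lambda$. Since $L^2(\mu)$ is separable, there is a countable ordinal $\kappa\ge1$ with $\cZ_\kappa^+=\cZ_\kappa$. We abbreviate $\E_\alpha=\E[\,\cdot\mid\cZ_\alpha]$. For each $1\le\alpha<\kappa$ we fix a family as in (i) over $\cZ_\alpha$ and call its members the \emph{$\alpha$-frames}.

\subsection{Pointed systems and joinings}\label{sec:pointed}

\begin{definition}
A \emph{pointed system} $(X,\mu,a)$ \emph{with Kronecker group} $K$ consists of a topological $\Gamma$-system $X$, an ergodic measure $\mu$, a point $a$ with $\supp\mu\subseteq\cO(a)$, and a continuous equivariant map $\theta$ from $X$ to a compactification $K$, such that $\theta(a)=e$ and $\theta$ generates $\cZ_1$ modulo $\mu$.
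\end{definition}

A \emph{joining} on $X^{k+1}$ is an invariant measure $\eta$ under which each of the coordinates $y_0,\dots,y_k$ has law $\mu$. We write $\eta^*$ for the law of $(y_1,\dots,y_k)$, and call $\eta$ \emph{stationary} if $(y_0,\dots,y_{k-1})$ also has law $\eta^*$. If $\eta$ is ergodic, the invariant functions $\theta(y_0)^{-1}\theta(y_j)$ are almost surely constants $s_1,\dots,s_k$, the \emph{offsets} of $\eta$. If $\eta$ is also stationary, then $s_j=s^j$, where $s=s_1$ is the \emph{step}.

We regard $\E_1f$ as a function on $K$. For $s\in K$, let $\mu^{(s)}$ be the joining on $X^2$ given by
\[
\int f\otimes h\,d\mu^{(s)}=\int_K\E_1f(z)\,\E_1h(zs)\,dm_K(z).
\]
Call $s$ \emph{regular} if $\mu^{(s)}$ is ergodic. The identity $\mu\times\mu=\int\mu^{(s)}\,dm_K(s)$ is the disintegration of $\mu\times\mu$ over $\theta(y_0)^{-1}\theta(y_1)$, and this function generates the invariant $\sigma$-algebra. Hence almost every $s$ is regular.

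\subsection{Power maps of nilpotent groups}

\begin{lemma}\label{lem:nilpotent}
A nilpotent group $\Gamma$ has $(P_k)$ if and only if $\Gamma^{\ab}/m\Gamma^{\ab}$ is finite for $1\le m\le k$. In that case, for every compactification $K$ and null set $N\subseteq K$, almost every $s\in K$ satisfies $s,\dots,s^k\notin N$.
\end{lemma}

\begin{proof}
If $\Gamma^{\ab}/m\Gamma^{\ab}$ is infinite, it is a direct sum of infinitely many nontrivial finite cyclic groups. Their product is a compactification in which all $m$th powers lie in the null set $\{e\}$.

Suppose that $\Gamma^{\ab}/m\Gamma^{\ab}$ is finite. It suffices to show that preimages of null sets under $s\mapsto s^m$ are null. Let $(\Gamma_i)$ be the lower central series and $K_i$ the closure of the image of $\Gamma_i$. The group $\Gamma_i/\Gamma_{i+1}$ is a quotient of $(\Gamma^{\ab})^{\otimes i}$, so its $m$th powers have finite index. Therefore $z\mapsto z^m$ maps $Z=K_i/K_{i+1}$ onto an open subgroup, and the assertion holds for $Z$.

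We deduce it for $L=K/K_{i+1}$ by induction on $i$, noting that $Z$ is central in $L$. If $N\subseteq L$ is a Borel null set, the cosets of $Z$ that meet $N$ in positive relative measure form a null set $\bar N\subseteq L/Z$. By induction, $s^mZ\notin\bar N$ for almost every $s$. For such $s$ we have $(sz)^m=s^mz^m\notin N$ for almost every $z\in Z$. Fubini's theorem completes the induction.
\end{proof}

\section{Joinings are compatible with the Furstenberg--Zimmer tower}\label{sec:joinings}

In this section and the next we fix a pointed system $(X,\mu,a)$ with Kronecker group $K$. Our goal here is Proposition \ref{prop:key}. We start with a variant of Furstenberg's relative unique ergodicity theorem \cite{Fur61}.

\begin{lemma}\label{lem:pair}
Let $s$ be regular, and let $\zeta$ be a joining on $X^2$ with $\theta(y_1)=\theta(y_0)s$ almost surely. Then $\zeta$ and $\mu^{(s)}$ agree on $\cB\otimes\cZ_\kappa$.
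\end{lemma}

\begin{proof}
We show by induction that they agree on $\cG=\cB\otimes\cZ_\alpha$. This is immediate for $\alpha=1$, and it passes to limit ordinals by approximation. Assume it for $\alpha<\kappa$. The definition of $\mu^{(s)}$ gives
\begin{equation}\label{eq:pair}
\E_{\mu^{(s)}}[h(y_1)\mid\cG]=\E_\alpha h(y_1)\qquad(h\in L^\infty(\mu)).
\end{equation}
Let $u\ne1$ be an $\alpha$-frame and $v=\E_\zeta[u(y_1)\mid\cG]$. The equation $v(\gamma y)=\rho_u(\gamma,y_1)v(y)$ holds $\zeta$-a.e. It involves only $\cG$-measurable functions, so it also holds $\mu^{(s)}$-a.e. Thus $v^*u(y_1)$ is invariant, and hence constant, with respect to $\mu^{(s)}$. The constant is $0$ by \eqref{eq:pair}, because $\E_\alpha u=0$. Using \eqref{eq:pair} again,
\[
0=\int|v^*u(y_1)|^2\,d\mu^{(s)}=\int v^*\,\E_\alpha(uu^*)(y_1)\,v\,d\mu^{(s)}=\int|v|^2\,d\mu^{(s)}.
\]
So $u(y_1)$ has zero conditional expectation on $\cG$ under both measures. By Theorem \ref{thm:FZ}\,(i), they agree on $\cB\otimes\cZ_{\alpha+1}$.
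\end{proof}

For a joining $\eta$ on $X^{k+1}$, let $\tilde\eta$ be the relatively independent extension of its restriction to $\cZ_\kappa^{\otimes(k+1)}$:
\[
\int f_0\otimes\dots\otimes f_k\,d\tilde\eta=\int\E_\kappa f_0\otimes\dots\otimes\E_\kappa f_k\,d\eta.
\]

\begin{lemma}\label{lem:tilde}
Let $\eta$ be an ergodic joining with regular offsets $s_1,\dots,s_k$. Then $\tilde\eta$ is an ergodic joining under which $(y_0,y_j)$ has law $\mu^{(s_j)}$ for $1\le j\le k$. Moreover, $\supp\eta\subseteq\supp\tilde\eta$, and $\tilde\eta$ is stationary if $\eta$ is.
\end{lemma}

\begin{proof}
The laws of the pairs are given by Lemma \ref{lem:pair}, and stationarity is clear. The inclusion of supports holds because $\E_\kappa1_U>0$ a.e.\ on $U$ for every Borel set $U$.

Let $F=\bigotimes_jf_j$, where $|f_j|\le1$ and $\E_\kappa f_i=0$ for some $i$. Then
\[
|\langle F\circ\gamma,F\rangle_{\tilde\eta}|\le\|\E_\kappa((f_i\circ\gamma)\bar f_i)\|_2 .
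\]
Since $\cZ_\kappa^+=\cZ_\kappa$, Theorem \ref{thm:FZ}\,(ii) and the mean ergodic theorem show that $F$ is orthogonal to the invariant functions. Any product of bounded functions is a linear combination of such functions $F$ and of a $\cZ_\kappa^{\otimes(k+1)}$-measurable product. The ergodic averages of the latter tend to a constant because $\eta$ is ergodic. Hence $\tilde\eta$ is ergodic.
\end{proof}

\begin{proposition}\label{prop:key}
Let $\eta$ be an ergodic joining on $X^{k+1}$ under which $(y_0,y_j)$ has law $\mu^{(s_j)}$ for $1\le j\le k$. Put $\cF_\alpha=\cB\otimes\cZ_\alpha^{\otimes k}$. Then for $1\le\alpha\le\kappa$, $1\le j\le k$, and $f\in L^\infty(\mu)$,
\[
\E_\eta[f(y_j)\mid\cF_\alpha]=\E_\alpha f(y_j).
\]
\end{proposition}

\begin{proof}
Modulo $\eta$, the $\sigma$-algebra $\cF_1$ is generated by $y_0$. The case $\alpha=1$ therefore follows from the definition of $\mu^{(s_j)}$. Limit ordinals are handled by martingale convergence.

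Assume the claim for $\alpha$. To prove it for $\alpha+1$, we may suppose that $\E_{\alpha+1}f=0$. With $F=f(y_j)$, the induction hypothesis gives
\[
\E_\eta[(F\circ\gamma)\bar F\mid\cF_\alpha]=\E_\alpha((f\circ\gamma)\bar f)(y_j).
\]
Applying Theorem \ref{thm:FZ}\,(ii) first to $\mu$ and then to $\eta$, we obtain $\E_\eta[F\mid\cF_\alpha^+]=0$. For every $\alpha$-frame $u$ and $1\le i\le k$, the entries of $u(y_i)$ generate an invariant $L^\infty(\cF_\alpha)$-module. Thus $\cF_{\alpha+1}\subseteq\cF_\alpha^+$, and $\E_\eta[F\mid\cF_{\alpha+1}]=0$.
\end{proof}

\section{Stationary joinings are realized by Erd\H{o}s progressions}\label{sec:realization}

We prove a statement in which stationarity plays no role.

\begin{theorem}\label{thm:realization}
There is a null set $N\subseteq K$, containing all non-regular elements, with the following property. For every $k\ge1$ and every ergodic joining $\eta$ on $X^{k+1}$ whose offsets lie outside $N$, there is $x\in X^k$ such that
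\[
\supp\tilde\eta\subseteq\cO(a,x)\qquad\text{and}\qquad x\in\supp\tilde\eta^*.
\]
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:realization} implies Theorem \ref{thm:dyn}]
By Lemma \ref{lem:tilde}, $\tilde\eta$ is stationary and ergodic, and $\supp\eta\subseteq\cO(a,x)$. Projecting to the first $k$ coordinates gives
\[
(x_1,\dots,x_k)\in\supp\tilde\eta^*\subseteq\cO(a,x_1,\dots,x_{k-1}).
\]
By Lemma \ref{lem:generic}, infinitely many elements of $\Gamma$ move $(a,x_1,\dots,x_{k-1})$ into any given neighborhood of $(x_1,\dots,x_k)$.
\end{proof}

\subsection{A topological model}
Let $\cA$ be the smallest closed $*$-subalgebra of $L^\infty(\mu)$ that contains the continuous functions and the entries of all $\alpha$-frames, and is invariant under $\Gamma$ and under $\E_\alpha$ for $1\le\alpha\le\kappa$. It is separable, since $\kappa$ is countable. The subalgebra $\cA_\alpha=\E_\alpha\cA=\cA\cap L^\infty(\cZ_\alpha)$ is dense in $L^2(\cZ_\alpha)$.

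The Gelfand spectra $Y$ of $\cA$ and $Y_\alpha$ of $\cA_\alpha$ are topological $\Gamma$-systems. Each carries an invariant measure of full support, which we again call $\mu$. There is a continuous equivariant map $p\colon Y\to X$, which is an isomorphism of measure-preserving systems. We write $\pi_\alpha$ for the continuous factor maps from $Y$, or from $Y_\beta$ with $\beta\ge\alpha$, onto $Y_\alpha$. We apply these maps to tuples coordinatewise.

For \emph{every} $z\in Y_\alpha$, define a measure $\mu_z$ on $Y$ by
\[
\int f\,d\mu_z=\E_\alpha f(z)\qquad(f\in\cA).
\]
The map $z\mapsto\mu_z$ is a continuous equivariant disintegration of $\mu$, and $\mu_z$ is concentrated on $\pi_\alpha^{-1}(z)$. We use the same symbol for the image of $\mu_z$ in $Y_\beta$, $\beta\ge\alpha$.

An almost sure identity between elements of $\cA$ holds everywhere on $Y$. If $u$ is an $\alpha$-frame, then $u$ is continuous on $Y_{\alpha+1}$, the matrix $\rho_u(\gamma,\cdot)=\E_\alpha((u\circ\gamma)u^*)$ is continuous and unitary on $Y_\alpha$, and
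\begin{equation}\label{eq:frame}
u(\gamma x)=\rho_u(\gamma,\pi_\alpha x)\,u(x)\qquad\text{for all }x\in Y_{\alpha+1}.
\end{equation}
The entries of the $\alpha$-frames are orthonormal in $L^2(Y_{\alpha+1},\mu_z)$ for each $z\in Y_\alpha$. Call $z$ \emph{complete} if they form an orthonormal basis. By Theorem \ref{thm:FZ}\,(i), Parseval's identity in $L^2(\mu_z)$ holds for a given $f\in\cA_{\alpha+1}$ at almost every $z$. Since $\cA_{\alpha+1}$ is separable, the complete points form a conull Borel set.

\subsection{The null set and the induction}
Fix countable bases of open sets in $X$ and in each $Y_\alpha$. For each limit ordinal $\lambda\le\kappa$, fix ordinals $1\le\lambda_1<\lambda_2<\cdots$ with supremum $\lambda$. Call $x\in Y_\lambda$ a \emph{density point} if $\mu_{\pi_{\lambda_n}x}(U)\to1$ for every basic open set $U\ni x$. By martingale convergence, almost every point is a density point. Let $Y^\circ$ be the conull Borel set of $x\in Y$ such that $\pi_\alpha x$ is complete for all $1\le\alpha<\kappa$, and $\pi_\lambda x$ is a density point for all limit ordinals $\lambda\le\kappa$.

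Choose a Borel map $\sigma\colon K\to Y_1$ with $\sigma\circ\theta\circ p=\pi_1$ a.e. Choose also a F{\o}lner sequence $\Phi$ along which $a$ is generic for $\mu$, and a decreasing base $(V_n)$ of open neighborhoods of $e\in K$. For $f\in C(Y_1)$ and $h\in C(K)$, we have
\begin{gather}
\avg|f\circ\sigma-h|(\gamma s)\longrightarrow\|f\circ\sigma-h\|_{L^1(m_K)},\label{eq:N1}\\
\frac1{m_K(V_n)}\int_{V_n}|f(\sigma(vs))-f(\sigma(s))|\,dm_K(v)\longrightarrow0\label{eq:N2}
\end{gather}
in $L^1(m_K)$ as functions of $s$, by the mean ergodic theorem and continuity of translation. Pass to subsequences of $(\Phi_n)$ and $(V_n)$ along which these limits hold almost everywhere for countable dense sets of $f$ and $h$. Then there is a null set $N$ such that every $s\notin N$ is regular, satisfies \eqref{eq:N1} and \eqref{eq:N2} for all $f$ and $h$, and satisfies
\begin{equation}\label{eq:N3}
\mu_{\sigma(s)}(Y^\circ)=1,\qquad\sigma(\gamma s)=\gamma\sigma(s)\quad(\gamma\in\Gamma).
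\end{equation}

Now let $\eta$ be an ergodic joining with offsets $s_1,\dots,s_k\notin N$. By Lemma \ref{lem:tilde} we may assume that $\eta=\tilde\eta$, and then Proposition \ref{prop:key} applies. Lifting the coordinates $1,\dots,k$ through $p$ turns $\eta$ into an ergodic measure $\eta_Y$ on $X\times Y^k$. Let $\eta_\alpha$ be its image in $X\times Y_\alpha^k$. As before, a star denotes the marginal on the last $k$ coordinates. Consider the $G_\delta$ sets
\[
\Omega_\alpha=\{z\in Y_\alpha^k:\ \supp\eta_\alpha\subseteq\cO(a,z)\ \text{ and }\ z\in\supp\eta_\alpha^*\}.
\]

\begin{proposition}\label{prop:induction}
There are measures $\xi_\alpha$ on $Y_\alpha^k$, $1\le\alpha\le\kappa$, such that $\xi_1$ is the point mass at $(\sigma(s_1),\dots,\sigma(s_k))$, $\xi_\alpha(\Omega_\alpha)=1$, and
\begin{equation}\label{eq:M}
\int f(x_j)F(\pi_\beta x)\,d\xi_\alpha(x)=\int\E_\beta f(z_j)F(z)\,d\xi_\beta(z)
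\end{equation}
for all $1\le\beta\le\alpha$, $1\le j\le k$, $f\in C(Y_\alpha)$, and $F\in C(Y_\beta^k)$.
\end{proposition}

Equation \eqref{eq:M} says that $\xi_\alpha$ projects to $\xi_\beta$, and that the conditional law of $x_j$ given $\pi_\beta x=z$ is $\mu_{z_j}$. In particular, the $j$th marginal of $\xi_\alpha$ is $\mu_{\sigma(s_j)}$. By \eqref{eq:N3}, the coordinates of $\xi_\alpha$-a.e.\ point are therefore complete if $\alpha<\kappa$, and are density points if $\alpha$ is a limit ordinal. The next three subsections prove the proposition by transfinite induction.

\subsection{The Kronecker factor}
Put $z_j=\sigma(s_j)$. We must show that $z\in\Omega_1$. The measure $\eta_1$ is the law of
\[
\big(y,\sigma(\theta(y)s_1),\dots,\sigma(\theta(y)s_k)\big)
\]
when $y$ has law $\mu$. Since $\gamma s_j=\theta(\gamma a)s_j$ and $a$ is generic along $\Phi$,
\[
\avg f_0(\gamma a)\prod_{j=1}^kh_j(\gamma s_j)\longrightarrow\int f_0(y)\prod_{j=1}^kh_j(\theta(y)s_j)\,d\mu(y)
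\]
for $f_0\in C(X)$ and $h_j\in C(K)$. Given $f_j\in C(Y_1)$, approximate $f_j\circ\sigma$ in $L^1(m_K)$ by continuous functions with the same bound. By \eqref{eq:N1}, the last display remains true for $h_j=f_j\circ\sigma$. In view of \eqref{eq:N3}, this says that $(a,z)$ is generic for $\eta_1$. So $\supp\eta_1\subseteq\cO(a,z)$.

Let $U_j$ be open neighborhoods of $z_j$. Apply \eqref{eq:N2} to a function that equals $1$ at $z_j$ and vanishes off $U_j$. It shows that the proportion of $v\in V_n$ with $\sigma(vs_j)\in U_j$ tends to $1$. Hence $\eta_1^*(\prod_jU_j)>0$, and $z\in\supp\eta_1^*$.

\subsection{Compact extensions}
Let $\alpha<\kappa$. We first show that convergence in the base forces convergence on the fibers.

\begin{lemma}\label{lem:transport}
Suppose that $\gamma_nz\to w$ in $Y_\alpha$ and that $w$ is complete. Along a subsequence, the limit $\iota(x)=\lim_n\gamma_nx$ exists for $\mu_z$-a.e.\ $x\in Y_{\alpha+1}$. The map $\iota$ sends $\mu_z$ to $\mu_w$. For each $\alpha$-frame $u$ there is a unitary matrix $R_u$ with $u\circ\iota=R_uu$ $\mu_z$-a.e.
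\end{lemma}

\begin{proof}
Pass to a subsequence along which $\rho_u(\gamma_n,z)$ has a limit $R_u$ for every $u$. Let $f\in C(Y_{\alpha+1})$ and $\eps>0$. Since $w$ is complete, there is a finite linear combination $f'$ of entries of $\alpha$-frames with $\|f-f'\|_{L^2(\mu_w)}<\eps$. By \eqref{eq:frame}, $f'\circ\gamma_n$ converges in $L^2(\mu_z)$. By continuity of the disintegration,
\[
\|(f-f')\circ\gamma_n\|_{L^2(\mu_z)}=\|f-f'\|_{L^2(\mu_{\gamma_nz})}\longrightarrow\|f-f'\|_{L^2(\mu_w)}<\eps.
\]
So $(f\circ\gamma_n)$ is Cauchy in $L^2(\mu_z)$. Along a further subsequence it converges almost everywhere for all $f$ in a countable dense set. This defines $\iota$, and its properties follow by passing to the limit.
\end{proof}

The second half of the next proof adapts the classical argument that lifts recurrence through isometric extensions \cite[Ch.~1]{Fur81}.

\begin{lemma}\label{lem:successor}
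If $z\in\Omega_\alpha$ has complete coordinates, there is a measure $\xi_z$ on $Y_{\alpha+1}^k$ with marginals $\mu_{z_1},\dots,\mu_{z_k}$ such that $\xi_z(\Omega_{\alpha+1})=1$.
\end{lemma}

\begin{proof}
Disintegrate $\eta_{\alpha+1}=\int\delta_y\times\zeta_{y,w}\,d\eta_\alpha(y,w)$. By Proposition \ref{prop:key} and Lemma \ref{lem:generic}, almost every $(y,w)\in\supp\eta_\alpha$ has the following properties:
\begin{itemize}
\item each $w_j$ is complete, and the $j$th marginal of $\zeta_{y,w}$ is $\mu_{w_j}$;
\item $\cO(w)=\supp\eta_\alpha^*$;
\item $\cO(y,v)=\supp\eta_{\alpha+1}$ for $\zeta_{y,w}$-a.e.\ $v$.
\end{itemize}
Fix such a point. Since $z\in\Omega_\alpha$, there are sequences in $\Gamma$ with
\[
\gamma_n(a,z)\to(y,w)\qquad\text{and}\qquad\gamma_n'w\to z.
\]
Apply Lemma \ref{lem:transport} to each coordinate in turn. Along subsequences, we obtain almost everywhere limits $\iota_j=\lim\gamma_n$, sending $\mu_{z_j}$ to $\mu_{w_j}$, and $\iota_j'=\lim\gamma_n'$, sending $\mu_{w_j}$ to $\mu_{z_j}$. Put $\tau_j=\iota_j'\circ\iota_j$, and let $\iota=\prod_j\iota_j$ and $\tau=\prod_j\tau_j$ be the product maps.

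Let $\mu_{z_j}=\int\nu_{j,v}\,d\mu_{w_j}(v)$ be the disintegration over $\iota_j$, and set
\[
\xi_z=\int\nu_{1,v_1}\times\dots\times\nu_{k,v_k}\,d\zeta_{y,w}(v).
\]
This measure has marginals $\mu_{z_j}$, and $\iota$ sends it to $\zeta_{y,w}$. For $\xi_z$-a.e.\ $x$ we have $\gamma_n(a,x)\to(y,\iota x)$, and hence
\[
\supp\eta_{\alpha+1}=\cO(y,\iota x)\subseteq\cO(a,x).
\]

It remains to show that $\xi_z$-a.e.\ $x$ lies in the closed invariant set $\Sigma=\supp\eta_{\alpha+1}^*$. We know that $\iota x\in\Sigma$. Each $\tau_j$ preserves $\mu_{z_j}$, so for almost every $x$ all the limits that define the iterates $\tau^rx$ exist. Therefore
\[
\tau^{r+1}x\in\cO(\iota\tau^rx)\subseteq\cO(\tau^rx)\qquad(r\ge0),
\]
and it follows that $\tau^rx\in\Sigma$ for all $r\ge1$.

On the other hand, $u\circ\tau_j=Q_{u,j}u$ $\mu_{z_j}$-a.e.\ for some unitary matrices $Q_{u,j}$. A countable product of unitary groups is a compact metrizable group, so there are integers $r_i\ge1$ with $Q_{u,j}^{r_i}\to I$ for all $u$ and $j$. Since $z_j$ is complete and composition with $\tau_j$ is an isometry, $f\circ\tau_j^{r_i}\to f$ in $L^2(\mu_{z_j})$ for every $f\in C(Y_{\alpha+1})$. Along a subsequence, $\tau^{r_i}x\to x$ for $\xi_z$-a.e.\ $x$. Thus $x\in\Sigma$.
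\end{proof}

The pairs $(z,\xi_z)$ that satisfy the conclusion of Lemma \ref{lem:successor} form a Borel set. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec}, we can choose $\xi_z$ as a universally measurable function of $z$. Put $\xi_{\alpha+1}=\int\xi_z\,d\xi_\alpha(z)$. Then $\xi_{\alpha+1}(\Omega_{\alpha+1})=1$. Equation \eqref{eq:M} holds for $\xi_{\alpha+1}$ and $\beta=\alpha$ by construction. For $\beta<\alpha$ it follows from the induction hypothesis and $\E_\beta\E_\alpha=\E_\beta$.

\subsection{Limit ordinals}
Let $\lambda\le\kappa$ be a limit ordinal. The measure $\int\prod_j\mu_{z_j}\,d\xi_{\lambda_n}(z)$ on $Y_\lambda^k$ satisfies \eqref{eq:M} for $\beta\le\lambda_n$. Let $\xi_\lambda$ be a weak* limit point of these measures. Then \eqref{eq:M} holds for all $\beta<\lambda$, and it is trivial for $\beta=\lambda$. We check that $\xi_\lambda(\Omega_\lambda)=1$.

Let $U_1,\dots,U_k\subseteq Y_\lambda$ be basic open sets, and let $0<\eps<1/k$. Put
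\[
R=\prod_jU_j,\qquad R_n=\{z\in Y_{\lambda_n}^k:\mu_{z_j}(U_j)>1-\eps\text{ for all }j\}.
\]
The sets $R_n$ are open. If the coordinates of $x\in R$ are density points, then $\pi_{\lambda_n}x\in R_n$ for all large $n$. This applies to almost every $x\in R$, both for $\eta_\lambda^*$ and for $\xi_\lambda$.

Suppose that $\eta_\lambda(V\times R)>0$ for a basic open set $V\subseteq X$. Then $\eta_{\lambda_n}(V\times R_n)>0$ for some $n$. For $z\in\Omega_{\lambda_n}$, let $\gamma_z$ be the first element in a fixed enumeration of $\Gamma$ with $\gamma_z(a,z)\in V\times R_n$. Under $\xi_\lambda$, conditionally on $\pi_{\lambda_n}x=z$, the point $\gamma_zx_j$ has law $\mu_{\gamma_zz_j}$. By the union bound, $\gamma_z(a,x)\in V\times R$ with probability at least $1-k\eps$. Since $\eps$ is arbitrary, the orbit of $(a,x)$ meets $V\times R$ almost surely. There are countably many boxes $V\times R$, so $\supp\eta_\lambda\subseteq\cO(a,x)$ for $\xi_\lambda$-a.e.\ $x$.

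Suppose next that $\eta_\lambda^*(R)=0$. Proposition \ref{prop:key} and the union bound give
\[
(1-k\eps)\,\eta_{\lambda_n}^*(R_n)\le\eta_\lambda^*(R)=0.
\]
The open set $R_n$ therefore misses $\Omega_{\lambda_n}$, so $\xi_{\lambda_n}(R_n)=0$ for every $n$. It follows that $\xi_\lambda(R)=0$. Thus $\xi_\lambda(\supp\eta_\lambda^*)=1$, which completes the proof of Proposition \ref{prop:induction}.

\subsection{The weakly mixing extension}

\begin{proof}[Proof of Theorem \ref{thm:realization}]
By Proposition \ref{prop:induction} there is a point $z\in\Omega_\kappa$. For $w\in Y_\kappa^k$, let $\mu_w=\prod_j\mu_{w_j}$, a measure on $Y^k$. Since $\eta=\tilde\eta$, we have $\eta_Y=\int\delta_y\times\mu_w\,d\eta_\kappa(y,w)$.

Let $O\subseteq X\times Y^k$ be open with $\eta_Y(O)>0$. By ergodicity the open set $\Gamma O$ is conull. The function $(y,w)\mapsto(\delta_y\times\mu_w)(\Gamma O)$ is invariant and lower semicontinuous, and it equals $1$ at some point of $\supp\eta_\kappa\subseteq\cO(a,z)$. Hence it equals $1$ at $(a,z)$. Letting $O$ range over a countable base, we find that $\supp\eta_Y\subseteq\cO(a,x)$ for $\mu_z$-a.e.\ $x$.

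The function $w\mapsto\mu_w(Y^k\setminus\supp\eta_Y^*)$ is lower semicontinuous and vanishes $\eta_\kappa^*$-a.e. So it vanishes at $z\in\supp\eta_\kappa^*$, and $\mu_z$-a.e.\ $x$ lies in $\supp\eta_Y^*$. If $x$ has both properties, then $p(x)\in X^k$ is the required point.
\end{proof}

\section{Unique ergodicity of systems of finite order}\label{sec:ue}

Let a group $G$ act minimally on a compact metrizable space $X$. The \emph{face group} $H_n\le G^{\{0,1\}^n}$ is generated by the tuples that equal some $g\in G$ on a face $\{\omega:\omega_i=1\}$ and equal $e$ elsewhere. Let $Q^n(X)$ be the closure of the union of the $H_n$-orbits of the constant tuples in $X^{\{0,1\}^n}$. Following \cite{GGY}, the system has \emph{order $k$} if $(x,\dots,x,x')\in Q^{k+1}(X)$ implies $x=x'$. A system of order $0$ is a point.

A system of order $k$ is a nilspace by \cite[Theorem 7.14]{GGY}. We only need the weak structure theorem for nilspaces \cite{CS,GMV}, in the following form; see \cite[\S7]{GGY}.

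\begin{theorem}\label{thm:weak}
Let $X$ be a minimal $G$-system of order $k\ge1$. There is a compact metrizable abelian group $(L,+)$, acting continuously and freely on $X$ and commuting with $G$, such that $X/L$ has order $k-1$. Moreover, for $c\in Q^{k+1}(X)$ and $l\in L^{\{0,1\}^{k+1}}$,
\begin{equation}\label{eq:alt}
c+l\in Q^{k+1}(X)\iff\sum_\omega(-1)^{|\omega|}l_\omega=0.
\end{equation}
\end{theorem}

By iteration, systems of finite order are distal.

\begin{proof}[Proof of Theorem \ref{thm:ue}]
The homeomorphism group of $X$ is separable and metrizable. We may therefore replace $G$ by a countable subgroup whose image is dense in that of $G$. We argue by induction on $k$, for all countable groups at once, starting from the trivial case $k=0$. Let $\pi\colon X\to W=X/L$ be as in Theorem \ref{thm:weak}. Let $\nu$ be the unique invariant measure on $W$. Its lift $\mu$ by the Haar measure of $L$ is invariant. Suppose that $\mu'\ne\mu$ is another invariant measure.

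\emph{Step 1: an invariant function.} As in \cite{Fur61}, we use Fourier analysis on the fibers. Disintegrate $\mu'=\int\mu'_w\,d\nu(w)$. For some nontrivial character $\chi$ of $L$, the function
\[
f(x)=\int\chi(x-x')\,d\mu'_{\pi x}(x')
\]
is not $\mu$-a.e.\ zero. It is $G$-invariant over a conull subset of $W$, and $|f|$ descends to $W$, where it is a.e.\ constant. Rescale $f$ and set it to zero over an invariant Borel null subset of $W$. We obtain an everywhere $G$-invariant function $f$ with $|f|=1$ a.e. It belongs to the class $\mathcal V$ of Borel functions $h$ with $|h|\le1$ and $h(x+l)=\chi(l)h(x)$ for all $x$ and $l$.

\emph{Step 2: measures on cubes.} Put $H=H_{k+1}$. For $w\in W$, let $M_w\subseteq Q^{k+1}(W)$ be the $H$-orbit closure of $(w,\dots,w)$. Since $W$ is distal, $H$ acts distally on $M_w$, and hence minimally. Each coordinate projection maps the $k$-dimensional cubes of the $H$-system $M_w$ into $Q^k(W)$. Thus $M_w$ has order $k-1$, and by induction it carries a unique $H$-invariant measure $\nu_w$.

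For $\omega\ne0$, the $\omega$-marginal of $\nu_w$ is $G$-invariant and so equals $\nu$. The diagonal action of $G$ normalizes $H$, so $g\nu_w=\nu_{gw}$. The set-valued map $w\mapsto M_w$ is lower semicontinuous. By Fort's theorem \cite{Fort}, it is continuous in the Hausdorff metric at some point $w_0$. If $w_i\to w_0$, every limit point of $(\nu_{w_i})$ is $H$-invariant and supported on $M_{w_0}$. Hence $w\mapsto\nu_w$ is continuous at $w_0$.

\emph{Step 3: the dual function.} Let $x\in X$, and let $c\in Q^{k+1}(W)$ satisfy $c_0=\pi x$. By compactness $c$ lifts to some $\tilde c\in Q^{k+1}(X)$. Adding a constant element of $L$, we may assume that $\tilde c_0=x$. For $h\in\mathcal V$, put
\[
\Pi_h(x,c)=\prod_{|\omega|\text{ odd}}h(\tilde c_\omega)\prod_{\substack{|\omega|\text{ even}\\ \omega\ne0}}\overline{h(\tilde c_\omega)},
\qquad
Dh(x)=\int\Pi_h(x,c)\,d\nu_{\pi x}(c).
\]
By \eqref{eq:alt}, $\Pi_h$ does not depend on the lift. The map $\tilde c\mapsto(x,c)$ is a continuous surjection between compact metrizable spaces, so $\Pi_h$ is Borel, and it is continuous when $h$ is. In the latter case $Dh$ is continuous at each point of $\pi^{-1}(w_0)$, by Step 2.

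For $h,h'\in\mathcal V$ the function $|h-h'|$ descends to $W$. Since the marginals of $\nu_w$ at $\omega\ne0$ equal $\nu$,
\[
\sup_X|Dh-Dh'|\le2^{k+1}\|h-h'\|_{L^1(\mu)}.
\]
Continuous members of $\mathcal V$ are $L^1(\mu)$-dense in $\mathcal V$, as one sees by averaging continuous approximations over $L$ against $\bar\chi$. Hence $Df$ has a point of continuity. It is also $G$-invariant, so it is constant by minimality.

For each $x$, the function $\Pi_f(x,\cdot)$ is $H$-invariant and has modulus one $\nu_{\pi x}$-a.e. Since $\nu_{\pi x}$ is ergodic, $|Df(x)|=1$. Finally, the definition gives $Df(x+l)=\chi(l)Df(x)$. This is impossible for a nonzero constant function, because $\chi$ is nontrivial.
\end{proof}

\section{Dynamical reformulation of the combinatorial results}\label{sec:reformulation}

The two lemmas of this section follow the reductions in \cite{KMRR2,KMRR,CM}.

\begin{lemma}\label{lem:correspondence}
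If $d^*(A)>0$, there are a pointed system $(X,\mu,a)$ and a clopen set $E\subseteq X$ with $\mu(E)>0$ and $A=\{\gamma:\gamma a\in E\}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ act on $X_0=\{0,1\}^\Gamma$ by $(\gamma x)(\beta)=x(\beta\gamma)$. Put $a_0=1_A$ and $E_0=\{x:x(e)=1\}$, so that $A=\{\gamma:\gamma a_0\in E_0\}$. Averaging $\delta_{\gamma a_0}$ along a suitable F{\o}lner sequence and taking an ergodic component, we get an ergodic measure $\mu_0$ on $\cO(a_0)$ with $\mu_0(E_0)>0$.

Up to equivalence, $L^2(\mu_0)$ contains countably many finite-dimensional irreducible representations. Let $K$ be the closure of the image of $\Gamma$ in the product of their unitary groups. Put $a=(a_0,e)$ and $X=\cO(a)\subseteq X_0\times K$. Let $\theta$ be the second projection and $E=X\cap(E_0\times K)$. By amenability, $\mu_0$ lifts to an invariant measure on $X$, and hence to an ergodic measure $\mu$.

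The map $\theta$ is $\cZ_1$-measurable by the Peter--Weyl theorem. We check that it generates $\cZ_1$. The space $L^2(\mu)$ is the closed span of the images of the bounded equivariant multiplication maps $L^2(\mu_0)\otimes V\to L^2(\mu)$, where $V\subseteq C(K)$ is invariant and finite-dimensional. The tensor product of the weakly mixing part of $L^2(\mu_0)$ with $V$ has no nonzero finite-dimensional subrepresentation. Hence every finite-dimensional irreducible subrepresentation of $L^2(\mu)$ extends continuously to $K$. If the vector $u$ lists an orthonormal basis of one of them, then $u(\gamma x)=\rho(\gamma)u(x)$ for a continuous representation $\rho$ of $K$. The function $\rho(\theta(x))^{-1}u(x)$ is invariant, so it is constant. Thus $u$ is a function of $\theta$.
\end{proof}

\begin{lemma}\label{lem:products}
In the setting of Lemma \ref{lem:correspondence}, let $(a,x_1,\dots,x_k)$ be an Erd\H{o}s progression with $t_mx_m\in E$ for $1\le m\le k$. Then there is an injective sequence $B$ with $t_mB^{(m)}\subseteq A$ for $1\le m\le k$.
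\end{lemma}

\begin{proof}
Put $x_0=a$ and $U_m=t_m^{-1}E$. We choose $b_1,b_2,\dots$ so that
\[
b_{i_1}\cdots b_{i_r}x_j\in U_{r+j}\qquad\text{whenever }r,j\ge0,\ \ 1\le r+j\le k,\ \ i_1<\dots<i_r.
\]
The case $r=0$ is the hypothesis, and the case $j=0$ is the conclusion. Suppose that this holds for indices less than $n$. For $1\le j\le k$, let $V_j$ be the intersection of the sets $(b_{i_1}\cdots b_{i_r})^{-1}U_{r+j}$ over $0\le r\le k-j$ and $i_1<\dots<i_r<n$. It is an open neighborhood of $x_j$. Any $b_n\notin\{b_1,\dots,b_{n-1}\}$ with $b_nx_{j-1}\in V_j$ for all $j$ continues the construction, and the Erd\H{o}s progression provides one.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Necessity}
We adapt the Straus-type construction of \cite{Ack}. Suppose that $(P_k)$ fails for a compactification $\phi\colon\Gamma\to K$ and a null set $N$, and let $0<\eps<1$. Choose a compact set $C\subseteq K\setminus\phi(\Gamma)N$ with $m_K(C)>1-\eps$. Let $C_n$ be its open $1/n$-neighborhood. Since $K$ is uniquely ergodic, there is a F{\o}lner sequence with $|\Phi_n\cap\phi^{-1}(C_n)|>(1-\eps)|\Phi_n|$ for all $n$. The set
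\[
A=\bigcup_n\big(\Phi_n\cap\phi^{-1}(C_n)\big)
\]
has $d^*(A)\ge1-\eps$, and $A\setminus\phi^{-1}(C_n)$ is finite for every $n$.

Suppose that $B$ is injective and $t_mB^{(m)}\subseteq A$ for $1\le m\le k$. Passing to a subsequence, we may assume that $\phi(b_i)\to s$. Given $m$ and $n$, fix $n<i_1<\dots<i_{m-1}$. For all large $i_m$, the image of $t_mb_{i_1}\cdots b_{i_m}$ lies in $C_n$. Letting $n\to\infty$ gives $\phi(t_m)s^m\in C$. Hence $s^m\notin N$ for $1\le m\le k$, contrary to the choice of $N$. This proves (i)$\Rightarrow$(ii).

\subsection{Sufficiency}
For the rest of the section let $d^*(A)>0$. Take $(X,\mu,a)$, $K$, and $E$ from Lemma \ref{lem:correspondence}, and $N$ from Theorem \ref{thm:dyn}.

\begin{lemma}\label{lem:existence}
For every $s\in K$ and $n\ge1$ there is a stationary ergodic joining on $X^{n+1}$ with step $s$.
\end{lemma}

\begin{proof}
For $n=1$, almost every ergodic component of $\mu^{(s)}$ will do. Given such a joining $\eta$ on $X^{n+1}$, glue two copies of it relatively independently, identifying the last $n$ coordinates of the first with the first $n$ coordinates of the second. The result is an invariant measure on $X^{n+2}$ under which $(y_0,\dots,y_n)$ and $(y_1,\dots,y_{n+1})$ both have law $\eta$. Since $\eta$ is ergodic, almost every ergodic component has the same property.
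\end{proof}

Assume $(P_k)$, and choose $s$ with $s,\dots,s^k\notin N$. Lemma \ref{lem:existence} and Theorem \ref{thm:dyn} give an Erd\H{o}s progression $(a,x_1,\dots,x_k)$ whose orbit closure contains the support of a joining. In particular $\supp\mu\subseteq\cO(x_m)$, so $t_mx_m\in E$ for some $t_m$. Lemma \ref{lem:products} now proves (ii)$\Rightarrow$(i).

\subsection{A common shift}
It suffices to find a stationary ergodic joining $\eta$ on $X^{k+1}$ whose offsets lie outside $N$ and which satisfies
\begin{equation}\label{eq:positive}
\eta(X\times E^k)>0.
\end{equation}
Indeed, the orbit of the progression given by Theorem \ref{thm:dyn} then meets the open set $X\times E^k$, and Lemma \ref{lem:products} applies with $t_1=\dots=t_k$.

\subsubsection*{Groups with $(P_\ell)$ for every $\ell$}
By Szemer\'edi's theorem \cite{Sze}, there is $n$ such that every subset of $\{1,\dots,n\}$ with at least $\mu(E)n$ elements contains a $k$-term arithmetic progression. Choose $s$ with $s,\dots,s^{kn}\notin N$, and a stationary ergodic joining on $X^{kn+1}$ with step $s$. The expected size of $\{1\le i\le n:y_i\in E\}$ is $\mu(E)n$. Hence there are $i$ and $1\le d\le n$ such that $y_i,y_{i+d},\dots,y_{i+(k-1)d}\in E$ with positive probability. Let $\eta$ be the law of $(y_0,y_d,\dots,y_{kd})$. It is a stationary ergodic joining with step $s^d$, and \eqref{eq:positive} follows from the stationarity of the longer joining.

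\subsubsection*{Abelian groups with $(P_k)$}
We use two published results. First, multiple ergodic averages for commuting actions of a countable abelian group converge in $L^2$ along every F{\o}lner sequence, and the limit does not depend on the sequence \cite{Aus,ZK}. This defines the Furstenberg joining $\Lambda$ on $X^{k+1}$,
\[
\int f_0\otimes\dots\otimes f_k\,d\Lambda=\lim_{n\to\infty}\avg\int\prod_{j=0}^kf_j(\gamma^jx)\,d\mu(x),
\]
which is stationary. Second, $\Lambda(X\times E^k)>0$ by the multiple recurrence theorem \cite[Theorem B]{Aus}. Under $\Lambda$, the function $\theta(y_0)^{-1}\theta(y_1)$ has law $m_K$. By Lemma \ref{lem:nilpotent}, its first $k$ powers almost surely avoid $N$. So it is enough to show that almost every ergodic component of $\Lambda$ is stationary. This is the counterpart of the exchange of coordinates in \cite{KMRR,AJS}.

Let $f_0,\dots,f_{k-1}\in C(X)$ be real. Put $F_0=\prod_jf_j(y_j)$ and $F_1=\prod_jf_j(y_{j+1})$, and let $P$ be the projection onto the invariant functions in $L^2(\Lambda)$. With $h_\gamma(x)=\prod_jf_j(\gamma^jx)$, define
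\[
c_i(\gamma,\beta)=\int h_\gamma(x)\,h_\gamma(\beta\gamma^ix)\,d\mu(x)\qquad(i=0,1).
\]
By the convergence theorem for $\Gamma^2$, the average of $c_i$ is the same along all F{\o}lner sequences of $\Gamma^2$. Using products of F{\o}lner sets in which one factor grows much faster than the other, we see that both iterated averages equal this common value.

Averaging first in $\gamma$ and then in $\beta$ gives $\langle F_0,PF_i\rangle$. Averaging first in $\beta$ gives $(\int h_\gamma\,d\mu)^2$, which does not depend on $i$. Hence $\langle PF_0,PF_1\rangle=\|PF_0\|^2$. Also $\|PF_1\|=\|PF_0\|$, because $\Lambda$ is stationary. Thus $PF_0=PF_1$. Letting the $f_j$ range over a countable dense set shows that almost every ergodic component is stationary. The proof of Theorem \ref{thm:main} is complete. \qed

\begin{example}\label{ex:shifts}
Let $V=\bigoplus_{\N}\F_4$ and $\Gamma=V\rtimes\F_4^\times$. Every element outside $V$ has order $3$. In a compactification, the closure of a nontrivial coset of $V$ has measure at least $1/3$, and on it squaring agrees with inversion, which preserves Haar measure. So $\Gamma$ has $(P_2)$.

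The group $V$ does not have $(P_2)$, so some $A\subseteq V$ of positive upper Banach density violates Theorem \ref{thm:main}\,(i) in $V$ for $k=2$. As $V$ has finite index, $A$ also has positive upper Banach density in $\Gamma$. If $tB^{(1)}\cup tB^{(2)}\subseteq A$ in $\Gamma$, then $b_j=(tb_1)^{-1}tb_1b_j\in V$ for $j\ge2$, and then $t\in V$. This contradicts the choice of $A$. Thus $(P_2)$ alone does not give a common shift.
\end{example}

\section{Proof of Corollary \ref{cor:main}}\label{sec:cor}

The equivalence is immediate from Theorem \ref{thm:main}, and (i) follows from Lemma \ref{lem:nilpotent}.

\begin{proof}[Proof of \textup{(ii)}]
In a compactification of $\Gamma$, the closure of a finite index subgroup is open. So $(P_k)$ passes from a finite index subgroup to $\Gamma$, and Lemma \ref{lem:nilpotent} settles the virtually nilpotent case.

Suppose that $\Gamma$ is simple and has a nontrivial compactification. By the Peter--Weyl theorem it has a nontrivial, hence faithful, finite-dimensional complex representation. Being amenable, it is then virtually solvable by the Tits alternative \cite{Tits}. This is impossible for an infinite simple group. So all compactifications are trivial, and $(P_k)$ holds for every $k$.
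\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
The group $\Z[1/2]\rtimes\Z$ is dense in $K=(\prod_{p}\F_p)\rtimes\widehat\Z$, where $p$ runs over the odd primes and $u\in\widehat\Z$ acts on $\F_p$ as multiplication by $2^u$. In $K$ we have
\[
(v,u)^2=((1+2^u)v,2u).
\]
Let $S(u)=\{p:2^u=-1\text{ in }\F_p\}$. We claim that $S(u)$ is infinite for almost every $u$. Almost every $u$ has finite $2$-adic valuation $r$ and, by the second Borel--Cantelli lemma, is divisible by infinitely many odd primes $q$. For each such $q$, the element $u$ is an odd multiple of $2^rq$. So $S(u)$ contains every prime factor of $x^q+1$, where $x=2^{2^r}$. The integers $(x^q+1)/(x+1)$ exceed $1$ and are pairwise coprime, which proves the claim.

Doubling is injective on $\widehat\Z$, so Fubini's theorem shows that
\[
N=\{(v,u):S(u)\text{ is finite}\}\cup\{(v,2u):S(u)\text{ is infinite and }v_p=0\text{ for all }p\in S(u)\}
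\]
is null. For every $s\in K$ it contains $s$ or $s^2$. Hence $(P_2)$ fails.
\end{proof}

\end{document}
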